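\documentclass{amsart}

\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{ltheorem}{Theorem}
\renewcommand{\theltheorem}{\Alph{ltheorem}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Hil}{\mathcal{H}}
\newcommand{\Mik}{\mathfrak{M}}
\newcommand{\Err}{\mathcal{E}}

\begin{document}

\title[Sharp bounds for the polygon multiplier]{Sharp bounds for the polygon multiplier \\ via weighted $L_2$ inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the growth of the $L_p$ norm of the Fourier multiplier of a regular $N$-gon, a problem which goes back to C\'ordoba's work of 1977. The norm is comparable to $(\log N)^{|1/2-1/p|}$ for $4/3<p<4$, and to $\log N$ at the two endpoints. In the open range, the best previous upper bound had an exponent four times as large. The same orders of growth hold for circular partial sums of double Fourier series. The proof has two ingredients. The first is a weighted $L_2$ inequality which controls the flat pieces of the multiplier by a single directional maximal function. The second is an induction on scales which reassembles those pieces with no further loss.
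\end{abstract}

\maketitle

\addtolength{\parskip}{+0.6ex}

\section*{{\bf Introduction}}

This paper is about the rate at which the disc multiplier fails to be bounded. Fefferman \cite{Fe71} showed that the characteristic function of the unit disc $\D$ is a Fourier multiplier on $L_p(\R^2)$ only for $p=2$. For $4/3\le p\le 4$ the failure is slight, since all Bochner--Riesz means of positive order are bounded \cite{CS,Fe73,Co77a}. C\'ordoba \cite{Co77b} measured it by replacing the disc with an inscribed regular $N$-gon $\Omega_N$. He proved that the norm of the corresponding multiplier $T_{\Omega_N}$ grows at most like a power of $\log N$ in this range. The problem is to find the right power. To the best of our knowledge, the sharpest estimates available for $4/3<p<4$ are
\[
(\log N)^{|\frac12-\frac1p|}\ \lesssim_{(p)}\ \|T_{\Omega_N}\|_{\B(L_p(\R^2))}\ \lesssim_{(p)}\ (\log N)^{4|\frac12-\frac1p|}.
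\]
The lower bound is Fefferman's argument with an optimal Besicovitch set. The upper bound is due to Accomazzo, Di Plinio, Hagelstein, Parissis and Roncal \cite{ADHPR}. We shall prove that the lower bound gives the true order.

Our starting point is the control of multipliers by maximal operators through inequalities of the form
\begin{equation}\label{W}\tag{W}
\int |Tf|^2\,w\ \lesssim\ \int |f|^2\,\mathcal{M}w .
\end{equation}
This idea originates with C\'ordoba and Fefferman \cite{CF}. We follow the form it takes in the work of Gonz\'alez-P\'erez, Junge and Parcet \cite{GJP} on group algebras. There, the Cauchy--Schwarz inequality dominates the square of each piece of the multiplier by a positive average. The averages are then moved to a norming weight, where one maximal operator absorbs all of them. The symbols in \cite{GJP} are of H\"ormander--Mikhlin type, and their pieces are put together by Littlewood--Paley theory.

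Two obstacles appear when the symbol is singular along a curve. First, \eqref{W} is false for the Hilbert transform and the Hardy--Littlewood operator, and each iteration of a maximal function in $N$ directions costs logarithms. Second, there are about $\log N$ dyadic distances to the curve, and Littlewood--Paley theory does not separate them. Our first result overcomes both obstacles. For $0<\delta\le1$, let $\Mik_\delta$ be the class of smooth functions $\mu$ supported in $[-1,1]$ with
\[
|\mu^{(n)}(s)|\le (|s|+\delta)^{-n}\qquad (0\le n\le 4).
\]

\begin{ltheorem}\label{ThmA}
Let $\gamma:\R\to\R$ be smooth with $1\le\gamma''\le2$, let $\mu\in\Mik_\delta$, and let $T_\mu$ be the Fourier multiplier with symbol $\mu(\xi_2-\gamma(\xi_1))$. If $f\in L_2\cap L_\infty(\R^2)$ and $\widehat f$ is supported in $\{|\xi_1|\le1\}$, then
\[
\|T_\mu f\|_4^4\ \le\ C\,\log(2/\delta)\,\|f\|_\infty^2\,\|T_\mu f\|_2^2
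\]
for an absolute constant $C$.
\end{ltheorem}

The proof divides the distances to the curve into a fixed number $K$ of layers, of equal thickness on a logarithmic scale. We estimate the interactions between layers by the scheme above, with $|T_\mu f|^2$ itself as the weight. What remains is a sum of rescaled copies of the same problem with $\delta^{2/K}$ in place of $\delta$. Because the right hand side contains $\|T_\mu f\|_2$ and not $\|f\|_2$, these copies add up with a constant independent of $K$, and the induction closes.

Several other tools are borrowed. Curvature enters through the biorthogonality of Fefferman and C\'ordoba \cite{Fe73,Co77a}, and parabolic rescaling is used as in \cite{TVV}. Splitting a square by its frequencies is familiar from the high--low method \cite{GMW}. Absorbing lower powers of the unknown norm is Cotlar's device \cite{Cot}. The only logarithm comes from the weak type bound of Str\"omberg and Katz \cite{St,Ka}.

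We now turn to the polygon. Set
\[
\alpha(p)=\Big|\frac12-\frac1p\Big|\quad\mbox{for }\ \frac43<p<4,\qquad \alpha(4/3)=\alpha(4)=1 .
\]

\begin{ltheorem}\label{ThmB}
For $4/3\le p\le 4$ and $N\ge3$,
\[
\|T_{\Omega_N}\|_{\B(L_p(\R^2))}\ \sim_{(p)}\ (\log N)^{\alpha(p)} .
\]
Moreover, $T_{\Omega_N}$ maps the Lorentz space $L_{4,1}$ into $L_4$ with norm $\lesssim(\log N)^{1/4}$.
\end{ltheorem}

The main content is the upper bound in the open range, together with the Lorentz space estimate behind it. We include the endpoints because of the jump of $\alpha$ from $1/4$ to $1$. It shows that interpolating a strong $L_4$ bound with $L_2$ cannot improve the exponent in \cite{ADHPR}.

Our last result concerns the disc itself. Write $\sigma_Rf(x)=\sum_{|n|\le R}\widehat f(n)e^{in\cdot x}$ for the circular partial sums on $\T^2$.

\begin{ltheorem}\label{ThmC}
Let $4/3\le p\le4$.
\begin{itemize}
\item[i)] Let $0<\delta\le 1$ and let $\mu\in C^\infty(\R)$ satisfy $|\mu^{(n)}(s)|\le(|s|+\delta)^{-n}$ for $0\le n\le6$. Then $\mu(1-|\xi|^2)$ is a multiplier on $L_p(\R^2)$ with norm $\lesssim_{(p)}(\log(2/\delta))^{\alpha(p)}$.
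\item[ii)] $\|\sigma_R\|_{\B(L_p(\T^2))}\sim_{(p)}(\log R)^{\alpha(p)}$ for $R\ge2$.
\item[iii)] Let $4/3<p<4$ and $a\ge0$. The symbol
\[
m_a(\xi)=\Big(\log\frac{e}{1-|\xi|^2}\Big)^{-a}\,\1_\D(\xi)
\]
is a multiplier on $L_p(\R^2)$ if $a>|\frac12-\frac1p|$, and is not if $a<|\frac12-\frac1p|$.
\end{itemize}
\end{ltheorem}

Logarithmic refinements of the Bochner--Riesz symbols in the plane were studied by Seeger \cite{Se}. Part iii) identifies the critical order inside the Carleson--Sj\"olin range. We do not decide the case $a=|\frac12-\frac1p|$.

\section{{\bf Weighted estimates}}\label{Sect1}

\subsection{Preliminaries}

We fix notation and collect the standard facts that we need.

\subsubsection{{\bf Notation}}

We use $\widehat f(\xi)=\int f(x)e^{-ix\cdot\xi}dx$ and write $m(D)$ for the multiplier with symbol $m$, where $D=(D_1,D_2)$. The \emph{spectrum} of $f$ is the support of $\widehat f$. Implicit constants are absolute unless a subscript indicates otherwise.

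Fix an even function $\beta\in C_c^\infty(-1,1)$ which equals $1$ on $[-\frac12,\frac12]$ and is nonincreasing on $\R_+$. Fix also $0\le\omega\in C_c^\infty(-1,1)$ with $\sum_{\nu\in\Z}\omega(\cdot-\nu)=1$.

\subsubsection{{\bf Local quadratic means}}

For $\rho>0$, the operator $P_\rho=e^{-|D_1|/\rho}$ is convolution in the first variable with the Poisson kernel $p_\rho(y)=\rho/(\pi(1+\rho^2y^2))$. Put
\[
S_\rho G=P_\rho(|G|^2),\qquad \|G\|_{(\rho)}=\|S_\rho G\|_2^{1/2}.
\]
The second quantity is a translation invariant norm. By the semigroup law it is nondecreasing in $\rho$, and it is at most $\|G\|_4$. For fixed $A>0$ the kernel of $\beta(D_1/A\rho)$ is dominated by a multiple of $p_\rho$. The Cauchy--Schwarz inequality therefore gives the pointwise bound
\begin{equation}\label{CS}
\big|\beta(D_1/A\rho)(G\overline H)\big|^2\ \lesssim_{(A)}\ S_\rho G\cdot S_\rho H .
\end{equation}

\begin{lemma}\label{Local}
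Let $(G_\nu)$ be a finite family in $L_2(\R^2)$, indexed by integers, such that $G_\nu$ has spectrum in $\{|\xi_1-\rho\nu|\le\rho\}$. Let $f\in L_\infty(\R^2)$. Then, almost everywhere,
\begin{itemize}
\item[i)] $|G_\nu|^2\lesssim S_\rho G_\nu$;
\item[ii)] $S_\rho\big(\sum_\nu G_\nu\big)\lesssim\sum_\nu S_\rho G_\nu$;
\item[iii)] $\sum_{\nu\in\Z}|\omega(D_1/\rho-\nu)f|^2\lesssim\|f\|_\infty^2$.
\end{itemize}
\end{lemma}

\begin{proof}
For i), write $G_\nu=\beta((D_1-\rho\nu)/2\rho)G_\nu$ and argue as for \eqref{CS}. For ii), note that $p_\rho(y)$ is comparable to
\[
\rho\Big(\frac{\sin^2(\rho y)}{(\rho y)^2}+\frac{\sin^2(\rho y+1)}{(\rho y+1)^2}\Big),
\]
which has spectrum in $[-2\rho,2\rho]$. With respect to any translate of this weight, $G_\nu(\cdot,x_2)$ and $G_{\nu'}(\cdot,x_2)$ are orthogonal when $|\nu-\nu'|>4$. For iii), we have
\[
\omega(D_1/\rho-\nu)f(x)=\int_\R\check\omega(y)f(x_1-y/\rho,x_2)\,e^{i\nu y}\,dy .
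\]
These are the Fourier coefficients of a $2\pi$-periodic function bounded by $C\|f\|_\infty$, so Bessel's inequality applies.
\end{proof}

\subsubsection{{\bf Maximal functions}}

Let $M$ be the uncentered Hardy--Littlewood operator on $\R$. We shall use the Fefferman--Stein inequality \cite{FS}
\begin{equation}\label{FS}
\int_\R (Mg)^2\,w\ \lesssim\ \int_\R|g|^2\,Mw\qquad(w\ge0).
\end{equation}
For a direction $v$ in the plane, let $M_v$ denote $M$ acting on each line parallel to $v$. If $V$ is a set of at most $N$ directions, $N\ge2$, and $M_V=\max_{v\in V}M_v$, then
\begin{equation}\label{Katz}
\big|\{M_Vw>t\}\big|\ \lesssim\ \frac{\log N}{t^2}\,\|w\|_2^2\qquad(t>0).
\end{equation}
This is due to Str\"omberg \cite{St} for equally spaced directions and to Katz \cite{Ka} in general.

\subsection{Control by one maximal function}

The following lemma is our substitute for \eqref{W}. It involves $Mw$ and no iterate of it. Set
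\[
\Psi(t)=\min\{t^{3/2},t^{5/2}\}.
\]

\begin{lemma}\label{Weighted}
Let $\Hil$ be a Hilbert space and let $T$ be a contraction on $L_2(\R;\Hil)$. Assume that, off the diagonal, $T$ is convolution with a $\B(\Hil)$-valued kernel $k$ satisfying $\|k'(t)\|\le t^{-2}$. Then, for $0\le w\in L_2(\R)$, $\lambda>0$ and $g\in L_2(\R;\Hil)$,
\[
\int_\R|Tg|^2\,w\ \lesssim\ \lambda\int_\R|Tg|^2+\lambda\int_\R|g|^2\,\Psi\Big(\frac{Mw}{\lambda}\Big).
\]
\end{lemma}

\begin{proof}
We may assume $w\ne0$, so that $0<Mw<\infty$ almost everywhere. For $\tau>0$, let $\mathcal J_\tau$ be the family of maximal dyadic intervals on which the mean of $w$ exceeds $\tau$. These means are at most $2\tau$, and $w\le\tau$ almost everywhere outside the intervals. Let $E_\tau$ replace a function by its mean on each $J\in\mathcal J_\tau$ and leave it unchanged elsewhere. Then
\begin{equation}\label{Etau}
\|E_\tau u\|_{L_2(w)}^2\le2\tau\|u\|_2^2 .
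\end{equation}

Suppose first that $g$ vanishes outside $\{Mw\le t\}$ and that $\tau\ge4t$. If $J\in\mathcal J_\tau$ and $Mw(y)\le t$, then $t\ge\tau|J|/(|J|+\operatorname{dist}(y,J))$. Hence $\operatorname{dist}(y,J)\ge d$, where $d=\tau|J|/2t\ge2|J|$. For $x,x'\in J$ we get
\[
|Tg(x)-Tg(x')|\ \lesssim\ |J|\int_{|x-y|\ge d}\frac{|g(y)|}{|x-y|^2}\,dy\ \lesssim\ \frac t\tau\,M|g|(x).
\]
Averaging in $x'$ and using \eqref{FS} gives
\begin{equation}\label{Osc}
\|(1-E_\tau)Tg\|_{L_2(w)}^2\ \lesssim\ \tau^{-2}t^3\,\|g\|_2^2\qquad(\tau\ge4t).
\end{equation}
With $\tau=4t$, \eqref{Etau} and \eqref{Osc} yield $\|Tg\|^2_{L_2(w)}\lesssim t\|g\|_2^2$. We use this together with \eqref{Etau} when $t>\lambda/4$, and \eqref{Osc} with $\tau=\lambda$ otherwise. In both cases
\[
\|(1-E_\lambda)Tg\|_{L_2(w)}^2\ \lesssim\ \lambda\min\big\{t/\lambda,(t/\lambda)^3\big\}\,\|g\|_2^2 .
\]

For general $g$, let $g_n$ be its restriction to $\{2^{n-1}\lambda<Mw\le2^n\lambda\}$, $n\in\Z$. The triangle and Cauchy--Schwarz inequalities give
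\[
\|(1-E_\lambda)Tg\|_{L_2(w)}^2\ \lesssim\ \lambda\sum_{n\in\Z}2^{|n|/2}\min\{2^n,2^{3n}\}\|g_n\|_2^2\ =\ \lambda\sum_{n\in\Z}\Psi(2^n)\|g_n\|_2^2 .
\]
It remains to apply \eqref{Etau} to $E_\lambda Tg$.
\end{proof}

We next apply the lemma in many directions at once. The resulting bound is a relative of the directional square function estimates in \cite{ADHPR}.

\begin{proposition}\label{Flat}
Let $\rho>0$ and $N\ge2$. For $1\le j\le N$, let $\ell_j$ be a real affine function on $\R$. Let $a_j(\eta,s)$ be compactly supported and smooth for $s\neq0$, with
\begin{equation}\label{FlatSymbol}
|\partial_\eta^i\partial_s^na_j(\eta,s)|\le\rho^{-i}|s|^{-n}\qquad(0\le i\le1,\ 0\le n\le3).
\end{equation}
Let $T_j$ be the multiplier with symbol $a_j(\xi_1,\xi_2-\ell_j(\xi_1))$. If $g_j\in L_2(\R^2)$ and $\sum_j|g_j|^2\le B^2$ for a constant $B$, then
\[
\Big\|\sum_jS_\rho(T_jg_j)\Big\|_2^2\ \lesssim\ B^2\log N\,\sum_j\|T_jg_j\|_2^2 .
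\]
\end{proposition}

\begin{proof}
Let $\Hil=L_2(\R,p_\rho(y)dy)$. Its dual is $L_2(\R,(1+\rho^2y^2)dy)$, up to a scalar factor in the norm. The Fourier transform carries this dual onto the Sobolev space with squared norm $\|h\|_2^2+\rho^2\|h'\|_2^2$. A multiplier $b(D)$ on the line therefore satisfies
\[
\|b(D)\|_{\B(\Hil)}\lesssim\|b\|_\infty+\rho\|b'\|_\infty .
\]
Thus $A_j(s)=a_j(D,s)$ satisfies $\|A_j^{(n)}(s)\|_{\B(\Hil)}\lesssim|s|^{-n}$ for $n\le3$. By Plancherel's theorem, the multiplier $\mathcal A_j$ with symbol $A_j$ is bounded on $L_2(\R;\Hil)$. A smooth dyadic decomposition in $s$ shows that its kernel satisfies
\[
\|k_j'(t)\|\lesssim\sum_{n\in\Z}4^n\min\{1,|2^nt|^{-3}\}\lesssim t^{-2}.
\]
So Lemma \ref{Weighted} applies to a fixed multiple of $\mathcal A_j$.

Fix $j$ and write $\ell_j(\eta)=u\eta+c$. For $g\in L_2(\R^2)$ and $z\in\R$, define $g^z\in L_2(\R;\Hil)$ by
\[
g^z(t)(y)=e^{-ict}g(z+y-ut,t).
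\]
Its Fourier transform in $(y,t)$ is $e^{iz\eta}\,\widehat g(\eta,s+\ell_j(\eta))$. Hence $(T_jg)^z=\mathcal A_jg^z$. Also $|g^z(t)|_\Hil^2=S_\rho g(z-ut,t)$.

Let $w\ge0$ have norm one in $L_2(\R^2)$. Apply Lemma \ref{Weighted} to $g_j^z$ with the weight $t\mapsto w(z-ut,t)$, and integrate in $z$. With $v_j=(-u,1)$ we obtain
\[
\int_{\R^2}S_\rho(T_jg_j)\,w\ \lesssim\ \lambda\|T_jg_j\|_2^2+\lambda\int_{\R^2}S_\rho g_j\ \Psi\Big(\frac{M_{v_j}w}\lambda\Big).
\]
Now sum in $j$. We have $\sum_jS_\rho g_j\le B^2$, and \eqref{Katz} for $V=\{v_j\}$ gives
\[
\int_{\R^2}\Psi\Big(\frac{M_Vw}{\lambda}\Big)\ \lesssim\ \frac{\log N}{\lambda^2}\int_0^\infty\frac{\Psi'(t)}{t^2}\,dt\ \lesssim\ \frac{\log N}{\lambda^2}.
\]
Consequently
\[
\int_{\R^2}\sum_jS_\rho(T_jg_j)\,w\ \lesssim\ \lambda\sum_j\|T_jg_j\|_2^2+\frac{B^2\log N}{\lambda}.
\]
Optimizing in $\lambda$ and taking the supremum over $w$ proves the assertion.
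\end{proof}

\begin{corollary}\label{Averaged}
Under the assumptions of Theorem \ref{ThmA}, and for $0<\rho\le\sqrt\delta$,
\[
\|T_\mu f\|_{(\rho)}^4\ \lesssim\ \log(2/\delta)\,\|f\|_\infty^2\,\|T_\mu f\|_2^2 .
\]
\end{corollary}

\begin{proof}
By monotonicity we may take $\rho=\sqrt\delta$. Let $f_\nu=\omega(D_1/\rho-\nu)f$; only $O(1/\rho)$ of these are nonzero. Let $\ell_\nu$ be the tangent to $\gamma$ at $\rho\nu$ and put $\varphi_\nu=\gamma-\ell_\nu$. On $f_\nu$, the operator $T_\mu$ acts with symbol $a_\nu(\xi_1,\xi_2-\ell_\nu(\xi_1))$, where
\[
a_\nu(\eta,s)=\beta\Big(\frac{\eta-\rho\nu}{2\rho}\Big)\,\mu\big(s-\varphi_\nu(\eta)\big).
\]
On the support of $a_\nu$ we have $|\varphi_\nu|\le4\delta$ and $|\varphi_\nu'|\le4\delta/\rho$. In particular $|s-\varphi_\nu|+\delta\sim|s|+\delta$, and \eqref{FlatSymbol} holds up to a constant. The result follows from Lemma \ref{Local} ii) and iii), Proposition \ref{Flat} and the inequality $\sum_\nu\|T_\mu f_\nu\|_2^2\le\|T_\mu f\|_2^2$.
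\end{proof}

\section{{\bf Symbols singular along a curve}}\label{Sect2}

To prove Theorem \ref{ThmA} we have to replace the norm $\|\cdot\|_{(\rho)}$ in Corollary \ref{Averaged} by the $L_4$ norm. Throughout this section $\gamma$ is as in that theorem and $r(\xi)=\xi_2-\gamma(\xi_1)$.

\subsection{Quartic forms}

Let $m(h,k)=\int e^{i(ah+bk)}d\vartheta(a,b)$ for a finite measure $\vartheta$ on $\R^2$, and write $\|m\|$ for the total variation of $\vartheta$. Let $e_1=(1,0)$. For $G_1,\dots,G_4\in L_2(\R^2)$ with compact spectra, put
\[
\Lambda_m(G_1,G_2,G_3,G_4)=\iint G_1(x+(a+b)e_1)\,\overline{G_2(x+ae_1)}\,G_3(x)\,\overline{G_4(x+be_1)}\,dx\,d\vartheta(a,b).
\]
We abbreviate $\Lambda_m(G)=\Lambda_m(G,G,G,G)$, so that $\Lambda_1(G)=\|G\|_4^4$. By H\"older's inequality
\begin{equation}\label{Holder}
|\Lambda_m(G_1,G_2,G_3,G_4)|\le\|m\|\prod_{j=1}^4\|G_j\|_4 .
\end{equation}
On the Fourier side, $\Lambda_m$ is a constant multiple of the integral of
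\[
m(h,k)\,\widehat{G}_1(\xi^1)\overline{\widehat{G}_2(\xi^2)}\widehat{G}_3(\xi^3)\overline{\widehat{G}_4(\xi^4)},\qquad h=\xi_1^1-\xi_1^2,\quad k=\xi_1^1-\xi_1^4,
\]
over the set $\xi^1-\xi^2+\xi^3-\xi^4=0$. In particular, if $m$ depends only on $h$, then $\Lambda_m(G)=\langle m(D_1)|G|^2,|G|^2\rangle$.

\begin{lemma}\label{Curvature}
Let $\rho,\rho'>0$ and assume that the spectra of $G_1,\dots,G_4$ lie in $\{|r|\le\rho\rho'\}$. If $m$ is supported in $\{|h|\ge\rho'\}$, or in $\{|k|\ge\rho'\}$, then
\[
|\Lambda_m(G_1,G_2,G_3,G_4)|\ \lesssim\ \|m\|\prod_{j=1}^4\|G_j\|_{(\rho)} .
\]
\end{lemma}

\begin{proof}
Exchanging $G_2$ and $G_4$ exchanges $h$ and $k$, so we treat the first case. With $\eta=\xi_1^1$, the assumption $\gamma''\ge1$ gives
\begin{align*}
|hk|&\le\big|\gamma(\eta)-\gamma(\eta-h)+\gamma(\eta-h-k)-\gamma(\eta-k)\big|\\
&=\big|r(\xi^1)-r(\xi^2)+r(\xi^3)-r(\xi^4)\big|\le4\rho\rho'
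\end{align*}
on the support of the integrand. Thus $|k|\le4\rho$ there, and we may multiply $m$ by $\beta(k/8\rho)^2$ without changing the form. The form then becomes the integral against $\vartheta$ of
\[
\big\langle\beta(D_1/8\rho)(H_1\overline{H_4}),\ \beta(D_1/8\rho)(H_2\overline{H_3})\big\rangle,
\]
where $H_j$ is a translate of $G_j$. By \eqref{CS} and the Cauchy--Schwarz inequality, this inner product is $O(\prod_j\|G_j\|_{(\rho)})$.
\end{proof}

A first consequence is a form of the classical $L_4$ square function estimate of \cite{Fe73,Co77a}.

\begin{corollary}\label{OneLayer}
If $G\in L_2(\R^2)$ has compact spectrum contained in $\{|r|\le A\rho^2\}$, then $\|G\|_4\lesssim_{(A)}\|G\|_{(\rho)}$.
\end{corollary}

\begin{proof}
Let $b(h)=\beta(h/2A\rho)^2$. Then $\|G\|_4^4=\Lambda_b(G)+\Lambda_{1-b}(G)$. Use \eqref{CS} for the first term and Lemma \ref{Curvature} with $\rho'=A\rho$ for the second.
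\end{proof}

\subsection{Separation of the layers}

Let $Q(\delta)$ be the least constant such that
\begin{equation}\label{DefQ}
\|T_\mu f\|_4^4\le Q(\delta)^4\,\|f\|_\infty^2\|T_\mu f\|_2^2
\end{equation}
for all $\gamma$, $\mu$ and $f$ as in Theorem \ref{ThmA}. It is a nonincreasing function of $\delta$.

Let us check that $Q(\delta)$ is finite. We have
\[
T_\mu f(x)=\int_\R\check\mu(t)\,\big(e^{it\gamma(D_1)}f\big)(x_1,x_2-t)\,dt,\qquad|\check\mu(t)|\lesssim_{(\delta)}(1+|t|)^{-4}.
\]
Let $\ell$ be the tangent to $\gamma$ at $0$. Up to a translation and a unimodular factor, $e^{it\gamma(D_1)}$ acts on $f$ with symbol $\beta(\xi_1/2)e^{it(\gamma-\ell)(\xi_1)}$. This function of $\xi_1$ has Sobolev $H^1$ norm $O(1+|t|)$, so its kernel has $L_1$ norm $O(1+|t|)$. Hence $\|T_\mu f\|_\infty\lesssim_{(\delta)}\|f\|_\infty$, which gives $Q(\delta)<\infty$.

Now fix an integer $K\ge4$ and admissible $\gamma,\mu,f$. Write $F=T_\mu f$ and normalize so that $\|f\|_\infty\|F\|_2=1$. Set
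\[
\theta=\delta^{1/2K},\qquad\rho_l=\theta^l\quad(l\in\Z),\qquad\Err=\big(\log(2/\delta)\big)^{1/4}Q(\delta)^3 .
\]
In the rest of this subsection $C$ and all implicit constants are independent of $K$, while $C_K$ may depend on $K$ only. Define
\[
U_0=F,\qquad U_l=\beta\big(r(D)/\rho_l^2\big)F\quad(1\le l\le K),\qquad U_l=0\quad(l>K).
\]
The \emph{layers} of $F$ are the functions $F_l=U_l-U_{l+1}$, $l\ge0$. Both $U_l$ and $F_l$ have spectrum in $\{|r|\le\rho_l^2\}$. The layers come from a nonnegative partition of unity, so
\begin{equation}\label{Orth}
\sum_l\|F_l\|_2^2\le\|F\|_2^2 .
\end{equation}

Since $\rho_l^2\ge\delta$ for $l\le K$, each $U_l$ is obtained from $f$ by a symbol in $C\Mik_\delta$, and $\|U_l\|_2\le\|F\|_2$. Write $F_l=T_{\mu_l}f$. For $l<K$ the function $\mu_l$ vanishes on $|s|\le\rho_{l+1}^2/2$, and for $l=K$ we have $\rho_{l+1}^2\le\delta$. In both cases
\begin{equation}\label{Class}
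\mu_l\in C\,\Mik_{\rho_{l+1}^2},\qquad\rho_{l+1}^2\ge\delta^2 .
\end{equation}
From \eqref{DefQ} and Corollary \ref{Averaged} we conclude that
\begin{equation}\label{Apriori}
\|U_l\|_4+\|F_l\|_4\lesssim Q(\delta),\qquad\|F_l\|_{(\rho_j)}\lesssim\big(\log(2/\delta)\big)^{1/4}\quad\mbox{for }j>l .
\end{equation}

Suppose that each $G_j$ is one of $F_l$, $U_l$, $U_{l+1}$, and that at least one is $F_l$. Suppose also that $m$ is supported in $\{|h|\ge\rho_{l-1}\}$ or in $\{|k|\ge\rho_{l-1}\}$. Since $\rho_l^2=\rho_{l+1}\rho_{l-1}$, Lemma \ref{Curvature} and \eqref{Apriori} give
\begin{equation}\label{Small}
|\Lambda_m(G_1,G_2,G_3,G_4)|\lesssim\|m\|\,\Err .
\end{equation}

\begin{proposition}\label{Layers}
We have $\displaystyle\|F\|_4^4\le C\sum_{l=0}^K\|F_l\|_4^4+C_K\Err$.
\end{proposition}

\begin{proof}
For $0\le i<K$ let $\Pi_i$ be the Fourier projection onto $\{2\rho_{i+1}<|\xi_1|\le2\rho_i\}$, and let $\Pi_K$ be the one onto $\{|\xi_1|\le2\rho_K\}$. The spectrum of $|F|^2$ lies in $\{|\xi_1|\le2\}$, so
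\begin{equation}\label{Bands}
\|F\|_4^4=\sum_{i=0}^K\big\|\Pi_i|F|^2\big\|_2^2 .
\end{equation}
For each $i$ we write $S_i=S_{\rho_i}$ and decompose
\[
F=A_i+B_i+U_{i+2},\qquad A_i=\sum_{l<i}F_l,\qquad B_i=F_i+F_{i+1}.
\]

We first dispose of $U_{i+2}$, which vanishes unless $i\le K-2$. The function $m(h)=1-\beta(h/2\rho_{i+1})$ is nonnegative, equals $1$ for $|h|\ge2\rho_{i+1}$ and is supported in $\{|h|\ge\rho_{i+1}\}$. Also $\|m\|\lesssim1$. Therefore
\begin{equation}\label{Inner}
\big\|\Pi_i|U_{i+2}|^2\big\|_2^2\le\Lambda_m(U_{i+2})=\sum_{l=i+2}^K\big(\Lambda_m(U_l)-\Lambda_m(U_{l+1})\big)\le C_K\Err .
\end{equation}
Indeed, $\rho_{i+1}\ge\rho_{l-1}$ for $l\ge i+2$, so each difference is a sum of four terms covered by \eqref{Small}.

Next, with $W_i=A_i+B_i$ we have $|F|^2-|U_{i+2}|^2=W_i\overline F+F\overline{W_i}-|W_i|^2$. Since $\Pi_i=\Pi_i\,\beta(D_1/4\rho_i)$, inequality \eqref{CS} gives
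\begin{align*}
\big\|\Pi_i\big(|F|^2-|U_{i+2}|^2\big)\big\|_2^2&\lesssim\int S_iW_i\,\big(S_iF+S_iW_i\big)\\
&\lesssim\int S_iB_i\cdot S_iF+\|B_i\|_4^4+\|A_i\|_{(\rho_i)}^2\big(\|F\|_4^2+\|A_i\|_4^2\big).
\end{align*}
The last term is at most $C_K\Err$, by \eqref{Apriori} and $\|A_i\|_{(\rho_i)}^2\le\|A_i\|_{(\rho_i)}\|A_i\|_4$.

In the first term we regard $|F|^2$ as a weight. All of its averages $S_iF$ are dominated by the single function $M_{e_1}(|F|^2)$, whose $L_2$ norm is $O(\|F\|_4^2)$. Summing in $i$ and using \eqref{Bands} and \eqref{Inner}, we obtain
\[
\|F\|_4^4\le C\Big\|\sum_iS_iB_i\Big\|_2\|F\|_4^2+C\sum_i\|B_i\|_4^4+C_K\Err .
\]
By the arithmetic--geometric mean inequality,
\begin{equation}\label{Reverse}
\|F\|_4^4\le C\sum_{i,j=0}^K\langle S_iB_i,S_jB_j\rangle+C\sum_i\|B_i\|_4^4+C_K\Err .
\end{equation}
The terms with $|i-j|\le1$ add up to at most $3\sum_i\|B_i\|_4^4$. For $j\ge i+2$ we exchange the two Poisson operators, which are self-adjoint and commute. By \eqref{Apriori},
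\[
\langle S_iB_i,S_jB_j\rangle=\langle S_jB_i,S_iB_j\rangle\le\|B_i\|_{(\rho_j)}\|B_i\|_4\|B_j\|_4^2\lesssim\Err .
\]
Since $\sum_i\|B_i\|_4^4\lesssim\sum_l\|F_l\|_4^4$, the assertion follows from \eqref{Reverse}.
\end{proof}

\begin{proposition}\label{Rescale}
For $0\le l\le K$,
\[
\|F_l\|_4^4\ \lesssim\ Q(\delta^{2/K})^4\,\|f\|_\infty^2\|F_l\|_2^2+\Err .
\]
\end{proposition}

\begin{proof}
Put $\rho=\rho_{l-1}$ and $b=\beta(\cdot/2\rho)$, and write
\[
1=b(h)b(k)+\big(1-b(h)\big)+b(h)\big(1-b(k)\big).
\]
By \eqref{Small}, the last two symbols contribute $O(\Err)$ to $\Lambda_1(F_l)=\|F_l\|_4^4$. For the first one, let $f_\nu=\omega(D_1/\rho-\nu)f$ and $F_{l,\nu}=T_{\mu_l}f_\nu$. The form $\Lambda_{b\otimes b}(F_{l,\nu_1},\dots,F_{l,\nu_4})$ vanishes unless $|\nu_j-\nu_1|\le6$ for all $j$. So \eqref{Holder} gives
\[
\|F_l\|_4^4\lesssim\sum_\nu\|F_{l,\nu}\|_4^4+\Err .
\]

Fix $\nu$, let $\ell$ be the tangent to $\gamma$ at $\rho\nu$, and make the affine change of frequency variables
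\[
\xi_1=\rho\nu+\rho\zeta_1,\qquad\xi_2=\ell(\xi_1)+\rho^2\zeta_2 .
\]
The spectrum of $f_\nu$ is carried into $\{|\zeta_1|\le1\}$. The symbol $\mu_l(r(\xi))$ becomes $\widetilde\mu(\zeta_2-\widetilde\gamma(\zeta_1))$, where
\[
\widetilde\gamma(t)=\rho^{-2}(\gamma-\ell)(\rho\nu+\rho t),\qquad\widetilde\mu(s)=\mu_l(\rho^2s).
\]
We have $1\le\widetilde\gamma''\le2$. The function $\widetilde\mu$ is supported in $[-\theta^2,\theta^2]$, and by \eqref{Class} it belongs to $C\Mik_{\theta^4}$, with $\theta^4=\delta^{2/K}$. Inequality \eqref{DefQ} is invariant under modulations and linear changes of variables. Hence
\[
\|F_{l,\nu}\|_4^4\lesssim Q(\delta^{2/K})^4\,\|f_\nu\|_\infty^2\|F_{l,\nu}\|_2^2 .
\]
Finally, $\|f_\nu\|_\infty\lesssim\|f\|_\infty$ and $\sum_\nu\|F_{l,\nu}\|_2^2\le\|F_l\|_2^2$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{ThmA}}]
Combine Propositions \ref{Layers} and \ref{Rescale} with \eqref{Orth}, and take the supremum over $\gamma$, $\mu$ and $f$. We get
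\[
Q(\delta)^4\le C_0\,Q(\delta^{2/K})^4+C_K\big(\log(2/\delta)\big)^{1/4}Q(\delta)^3,
\]
where $C_0$ does not depend on $K$. As $Q(\delta)$ is finite, Young's inequality gives
\[
Q(\delta)^4\le2C_0\,Q(\delta^{2/K})^4+C_K'\log(2/\delta).
\]
Fix $K\ge\max\{4,8C_0\}$ and put $y(t)=Q(e^{-t})^4/t$. Then
\[
y(t)\le\tfrac12\,y(2t/K)+2C_K'\qquad(t\ge1).
\]
By the monotonicity of $Q$, the function $y$ is bounded on $[2/K,1]$. Iterating the last inequality shows that it is bounded on $[1,\infty)$. Thus $Q(\delta)^4\lesssim\log(2/\delta)$ for all $0<\delta\le1$.
\end{proof}

\subsection{Radial symbols}

We pass to $L_p$ bounds by means of the following lemma.

\begin{lemma}\label{Interp}
Let $T$ be a Fourier multiplier whose symbol is bounded by $1$. Assume that, for some $A\ge1$,
\begin{equation}\label{Restricted}
\|Tf\|_4\le A\,\|f\|_\infty^{1/2}\|f\|_2^{1/2}\qquad(f\in L_2\cap L_\infty).
\end{equation}
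\begin{itemize}
\item[i)] $T:L_{4,1}\to L_4$ has norm $\lesssim A$, and $\|T\|_{\B(L_p)}\lesssim_{(p)}A^{4|\frac12-\frac1p|}$ for $\frac43<p<4$.
\item[ii)] If $\|T\|_{\B(L_8)}\le B$ with $B\ge2$, then $\|T\|_{\B(L_{4/3})}=\|T\|_{\B(L_4)}\lesssim A(\log B)^{3/4}$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{Restricted}, $\|Tf\|_4\le A|E|^{1/4}$ whenever $|f|\le\1_E$. This is the $L_{4,1}$ bound. Real interpolation with $L_2$ and duality give the rest of i).

For ii), let $n$ be the least integer with $u=2^n\ge B^2$, and let $f$ be an integrable simple function. For $j\in\Z$ write $f=f_j^-+f_j^0+f_j^+$, where $f_j^-$ is the part of $f$ on $\{|f|<u^{j-1}\}$ and $f_j^+$ is the part on $\{|f|\ge u^{j+2}\}$. At every point, one of $|Tf_j^-|$, $|Tf_j^0|$, $|Tf_j^+|$ is at least $|Tf|/3$. On the set $\{u^j\le|Tf|<u^{j+1}\}$ we thus have
\[
|Tf|^4\lesssim|Tf_j^0|^4+u^{-4j}|Tf_j^-|^8+u^{2j+2}|Tf_j^+|^2 .
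\]
Integrate and sum in $j$. The last two terms contribute $O(B^8u^{-4}+u^{-2})\|f\|_4^4$, which is $O(\|f\|_4^4)$. The function $f_j^0$ has at most $3n$ dyadic level sets. Applying \eqref{Restricted} on each of them and then H\"older's inequality gives $\|Tf_j^0\|_4\lesssim An^{3/4}\|f_j^0\|_4$. Since $\sum_j\|f_j^0\|_4^4=3\|f\|_4^4$, this proves ii).
\end{proof}

To describe the circle, we fix a smooth function $\gamma$ with $1\le\gamma''\le2$ and $\gamma(\eta)=-\sqrt{1-\eta^2}$ for $|\eta|\le\frac12$. A \emph{chart cut-off} is a smooth function supported in the interior of
\[
\mathcal U=\big\{|\xi_1|\le\tfrac12,\ |r(\xi)|\le\tfrac14\big\}.
\]
We also fix finitely many rotated chart cut-offs whose sum is $1$ near the unit circle.

\begin{proof}[{\bf Proof of Theorem \ref{ThmC} i)}]
Away from the circle, $\mu(1-|\xi|^2)$ satisfies Mikhlin's condition uniformly in $\delta$, so that part is uniformly bounded on $L_4$. Let $\chi$ be a chart cut-off and use the coordinates $\eta=\xi_1$, $s=r(\xi)$. On $\mathcal U$ we have $1-|\xi|^2=s\,q(\eta,s)$, where $q=-2\gamma(\eta)-s$ is smooth and takes values in $[1,3]$. Hence $a(\eta,s)=\chi(\xi)\mu(1-|\xi|^2)$ satisfies
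\[
|\partial_\eta^i\partial_s^na(\eta,s)|\lesssim(|s|+\delta)^{-n}\qquad(i\le2,\ n\le4).
\]
Expanding in a Fourier series in $\eta\in[-1,1]$, we obtain
\[
a(\eta,s)=\beta(\eta)\sum_{j\in\Z}\frac{e^{i\pi j\eta}}{1+j^2}\,\mu_j(s),\qquad\mu_j\in C\Mik_\delta .
\]
The exponentials act as translations. Theorem \ref{ThmA}, applied to $\beta(D_1)f$, now shows that
\begin{equation}\label{RadialRestricted}
\big\|\mu(1-|D|^2)f\big\|_4\lesssim\big(\log(2/\delta)\big)^{1/4}\|f\|_\infty^{1/2}\|f\|_2^{1/2}.
\end{equation}
By Mikhlin's theorem the norm on $L_8$ is $O(\delta^{-2})$. Lemma \ref{Interp} completes the proof.
\end{proof}

\section{{\bf Sharp truncations}}\label{Sect3}

\subsection{Lower bounds}

The next proposition applies to any symbol which resembles $\1_\D$ at a certain distance from the circle. Part i) is the argument of Fefferman and Meyer \cite{Fe71} in quantitative form, with the Besicovitch set of Keich \cite{Ke}.

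\begin{proposition}\label{Lower}
There are constants $\varepsilon_0>0$ and $X_0$ such that the following holds for $X\ge X_0$ and $\kappa=\log X$.
\begin{itemize}
\item[i)] Suppose that $|m|\le\kappa$, and that $|m-\1_\D|\le\varepsilon_0$ wherever $\kappa^{-3}\le X\big|1-|\xi|^2\big|\le\kappa^3$. Then $\|m(D)\|_{\B(L_p)}\gtrsim\kappa^{|\frac12-\frac1p|}$ for $1<p<\infty$.
\item[ii)] Suppose that $|m|\le1$, and that $m=\1_\D$ wherever $\big|1-|\xi|^2\big|\ge X^{-3/2}$. Then $\|m(D)\|_{\B(L_p)}\gtrsim\kappa^{\alpha(p)}$ for $\frac43\le p\le4$.
\end{itemize}
\end{proposition}

\begin{proof}
By duality we may assume $p\ge2$. For a unit vector $e$ put
\[
T_e=m(e+D/X),\qquad H_e=\1_{\{\xi\cdot e<0\}}(D).
\]
Each $T_e$ is conjugate to $m(D/X)$ by a modulation. The Marcinkiewicz--Zygmund theorem therefore gives
\begin{equation}\label{MZ}
\Big\|\Big(\sum_j|T_{e_j}g_j|^2\Big)^{\frac12}\Big\|_p\le\|m(D)\|_{\B(L_p)}\Big\|\Big(\sum_j|g_j|^2\Big)^{\frac12}\Big\|_p
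\end{equation}
for any unit vectors $e_j$. We shall compare $T_e$ with $H_e$ using
\begin{equation}\label{Zoom}
X\big(|e+\xi/X|^2-1\big)=2\,\xi\cdot e+|\xi|^2/X .
\end{equation}
Fix $0\le\phi\in C_c^\infty(-\frac12,\frac12)$ with integral one, positive on $[-\frac14,\frac14]$. Let $\mathcal R$ be the projection onto negative frequencies on the line. Off the diagonal, its kernel is a nonzero multiple of $1/t$.

i) Choose an integer $k$ with $n=2^k\sim X^{1/4}$. For $\epsilon\in\{0,1\}^k$ define
\[
\ell_\epsilon(t)=\sum_{i=1}^k\epsilon_i2^{-i}\Big(t-\frac ik\Big),\qquad E=\bigcup_\epsilon\Big\{0\le x_1\le1,\ |x_2-\ell_\epsilon(x_1)|\le\frac1n\Big\}.
\]
If $(i-1)/k\le t\le i/k$, the terms of $\ell_\epsilon(t)$ with index at least $i$ add up to $O(2^{-i}/k)$. The section of $E$ above $t$ is then covered by $2^{i-1}$ intervals of length $O(2^{-i}/k+2^{-k})$. Hence $|E|\lesssim1/k$. If $2\le t\le3$ and $\epsilon,\epsilon'$ first differ at the index $i$, then
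\[
|\ell_\epsilon(t)-\ell_{\epsilon'}(t)|\ge\Big(t-\frac ik\Big)\Big(2^{-i}-\sum_{i<j\le k}2^{-j}\Big)\ge\frac1n .
\]
So the $n$ functions $g_\epsilon(x)=\phi(x_1-\frac52)\,\phi(n(x_2-\ell_\epsilon(x_1)))$ have disjoint supports, each of measure at most $1/n$, and $\sum_\epsilon\|g_\epsilon\|_2^2\sim1$.

Fix $\epsilon$, and let $v=(1,\ell_\epsilon')$ and $e=e_\epsilon=v/|v|$. Then
\[
|\widehat g_\epsilon(\xi)|=\frac1n\,\big|\widehat\phi(\xi\cdot v)\,\widehat\phi(\xi_2/n)\big|,\qquad H_eg_\epsilon(x)=\mathcal R\phi(x_1-\tfrac52)\,\phi\big(n(x_2-\ell_\epsilon(x_1))\big).
\]
In particular $\|H_eg_\epsilon\|_{L_2(E)}\ge c\|g_\epsilon\|_2$ for an absolute constant $c>0$. On the set
\[
\big\{\kappa^{-3}\le|\xi\cdot e|\le\kappa,\ |\xi_2|\le n\kappa\big\}
\]
we have $|\xi|^2/X\le\kappa^{-3}$ for large $X$. By \eqref{Zoom}, the symbols of $T_e$ and $H_e$ differ there by at most $\varepsilon_0$. The complement of this set carries a fraction $O(\kappa^{-3})$ of $\|\widehat g_\epsilon\|_2^2$. Thus
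\[
\|(T_e-H_e)g_\epsilon\|_2\le(\varepsilon_0+C\kappa^{-1/2})\|g_\epsilon\|_2\le\frac c2\|g_\epsilon\|_2
\]
if $\varepsilon_0=c/4$ and $X$ is large. By H\"older's inequality and \eqref{MZ},
\[
1\lesssim\int_E\sum_\epsilon|T_{e_\epsilon}g_\epsilon|^2\lesssim|E|^{1-\frac2p}\,\|m(D)\|_{\B(L_p)}^2 .
\]
Since $k\sim\kappa$, this proves i).

ii) For large $X$ the hypotheses of i) hold, so only $p=4$ remains. Let $n=\lfloor X^{1/100}\rfloor$, take $n$ equally spaced unit vectors $e_j$, and put
\[
g_j(x)=\psi(x\cdot e_j)\,\phi(x\cdot e_j^\perp),\qquad\psi=\1_{[0,n]}*\phi .
\]
The function $\sum_j|g_j|^2$ is $O(n/(1+|x|))$ and vanishes for $|x|>n+1$. Hence $\|\sum_j|g_j|^2\|_2^2\lesssim n^2\log n$.

On the other hand, $H_{e_j}g_j(x)=\mathcal R\psi(x\cdot e_j)\phi(x\cdot e_j^\perp)$, and $|\mathcal R\psi|\gtrsim\log n$ on $[-\sqrt n,-1]$. If $2\le|x|\le\sqrt n$, there are $\gtrsim n/|x|$ indices $j$ with $x\cdot e_j\le-1$ and $|x\cdot e_j^\perp|\le\frac14$. Therefore
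\[
\Big\|\sum_j|H_{e_j}g_j|^2\Big\|_2^2\gtrsim n^2(\log n)^5 .
\]

By \eqref{Zoom}, the symbols of $T_{e_j}$ and $H_{e_j}$ agree unless $|\xi|\ge X^{1/4}$ or $|\xi\cdot e_j|\le X^{-1/2}$. Also $|\widehat g_j(\xi)|\lesssim n(1+|\xi|)^{-10}$. The Hausdorff--Young inequality gives
\[
\sum_j\|(T_{e_j}-H_{e_j})g_j\|_4\lesssim n^2X^{-3/8}\le1 .
\]
Now \eqref{MZ} yields $\|m(D)\|_{\B(L_4)}\gtrsim\log n\sim\kappa$.
\end{proof}

\subsection{The polygon}

The polygon differs from a smooth radial symbol by a function which lives in one thin annulus. Proposition \ref{Flat} handles this difference directly.

\begin{proof}[{\bf Proof of Theorem \ref{ThmB}}]
The polygon is a union of $N$ triangles, and the multiplier of a triangle is a product of three half-plane projections. So $1\le\|T_{\Omega_N}\|_{\B(L_q)}\lesssim_{(q)}N$ for $1<q<\infty$, and we may assume that $N$ is large. Put $\rho=1/N$ and $\delta=\rho^2$. Since $\sin^2(\pi/N)\le10\delta$,
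\begin{equation}\label{Sandwich}
\{1-|\xi|^2\ge10\delta\}\subset\Omega_N\subset\overline\D .
\end{equation}
The lower bounds follow from Proposition \ref{Lower} ii) with $X=N$. By Lemma \ref{Interp}, it remains to prove \eqref{Restricted} for $T_{\Omega_N}$ with $A\lesssim(\log N)^{1/4}$.

Let $b(\xi)=\beta((1-|\xi|^2)/20\delta)$. By \eqref{Sandwich},
\[
\1_{\Omega_N}=(1-b)\1_\D+b\,\1_{\Omega_N}.
\]
The first term is covered by \eqref{RadialRestricted}. For the second, it suffices to treat $\chi b\,\1_{\Omega_N}$, where $\chi$ is a chart cut-off and the polygon has been rotated arbitrarily. Write $F=(\chi b\,\1_{\Omega_N})(D)f$.

The lower sides of $\Omega_N$ are graphs of affine functions $\ell_j$. Their projections cut $[-\frac12,\frac12]$ into intervals $I_j$, all of length $\sim\rho$ except possibly the two extreme ones. A point $\xi\in\mathcal U$ with $\xi_1\in I_j$ belongs to $\Omega_N$ exactly when $\xi_2\ge\ell_j(\xi_1)$. Consider the pairs $(\nu,j)$ for which $I_j$ meets $[\rho(\nu-1),\rho(\nu+1)]$. There are $O(N)$ of them, and each $\nu$ occurs $O(1)$ times. Let $T_{\nu j}$ have the symbol
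\[
\1_{\{\xi_2\ge\ell_j(\xi_1)\}}\ \beta\Big(\frac{\xi_1-\rho\nu}{2\rho}\Big)\,\chi(\xi)\,b(\xi),
\]
and set $G_{\nu j}=T_{\nu j}\,\omega(D_1/\rho-\nu)f$. Then
\[
F=\sum_{(\nu,j)}\1_{I_j}(D_1)\,G_{\nu j}.
\]

Use the coordinates $\eta=\xi_1$, $s=\xi_2-\ell_j(\xi_1)$. The $j$-th side is a chord of length $O(\rho)$. The support of the symbol of $T_{\nu j}$ lies within $O(\rho)$ of this chord and within $O(\delta)$ of the circle. On that support we therefore have
\[
|s|\lesssim\delta,\qquad\partial_\eta(1-|\xi|^2)=-2\,\xi\cdot(1,\ell_j')=O(\rho),
\]
and all other derivatives of $1-|\xi|^2$ are $O(1)$. So a derivative in $\eta$ costs $O(1/\rho)$, and a derivative in $s\neq0$ costs $O(1/\delta)=O(1/|s|)$. This is \eqref{FlatSymbol}, up to a constant.

The spectrum of $F$ is compact and lies in $\{|r|\le C\rho^2\}$. We apply in turn Corollary \ref{OneLayer}, Lemma \ref{Local} ii), the $L_4(\ell_2)$ bound for projections onto intervals in one fixed variable, and Lemma \ref{Local} i):
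\begin{align*}
\|F\|_4^2\lesssim\|S_\rho F\|_2&\lesssim\Big\|\sum_{(\nu,j)}|\1_{I_j}(D_1)G_{\nu j}|^2\Big\|_2\\
&\lesssim\Big\|\sum_{(\nu,j)}|G_{\nu j}|^2\Big\|_2\lesssim\Big\|\sum_{(\nu,j)}S_\rho G_{\nu j}\Big\|_2 .
\end{align*}
By Proposition \ref{Flat}, Lemma \ref{Local} iii) and Plancherel's theorem, the last quantity is $O((\log N)^{1/2}\|f\|_\infty\|f\|_2)$, as required.
\end{proof}

\subsection{Circular sums and logarithmic means}

We need two transference theorems, valid for $1<p<\infty$. By de Leeuw \cite{dL}, a continuous multiplier on $L_p(\R^2)$ restricts to a multiplier on $L_p(\T^2)$ with no larger norm. By Jodeit \cite{Jo}, if $(c_n)_{n\in\Z^2}$ is a multiplier on $L_p(\T^2)$ with norm $A$, then
\[
\sum_{n\in\Z^2}c_n\,(1-|\xi_1-n_1|)_+(1-|\xi_2-n_2|)_+
\]
is a multiplier on $L_p(\R^2)$ with norm $\lesssim_{(p)}A$.

\begin{proof}[{\bf Proof of Theorem \ref{ThmC} ii)}]
Put $R_0^2=\lfloor R^2\rfloor+\frac12$ and $\delta=1/(2R_0^2)$. Fix a smooth function $\phi$ equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$, and let $\mu=\phi(\cdot/\delta)$. Since $|n|^2$ is an integer, $\mu(1-|n/R_0|^2)=\1_{\{|n|\le R\}}$ on $\Z^2$. The upper bound follows from part i), dilation invariance and de Leeuw's theorem.

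For the lower bound we may assume that $R$ is large. Let $\widetilde m$ be Jodeit's extension of the symbol of $\sigma_R$ and let $m(\xi)=\widetilde m(R\xi)$. Then $0\le m\le1$, and $m=\1_\D$ wherever $\big||\xi|-1\big|\ge2/R$. Proposition \ref{Lower} ii) applies with $X=\sqrt R$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{ThmC} iii)}]
Let $\delta_j=2^{-2^j}$ for $j\ge0$, and put
\[
\mu_j(s)=\big(\log(e/s)\big)^{-a}\big(\beta(s/\delta_j)-\beta(s/\delta_{j+1})\big)\quad(s>0),\qquad\mu_j(s)=0\quad(s\le0).
\]
Then $m_a(\xi)-\sum_j\mu_j(1-|\xi|^2)$ is smooth and compactly supported. Moreover $|\mu_j^{(n)}(s)|\lesssim_{(a)}2^{-ja}(|s|+\delta_{j+1})^{-n}$ for $n\le6$. By part i), the $j$-th term has multiplier norm $\lesssim_{(a,p)}2^{j(\alpha(p)-a)}$. These norms are summable if $a>\alpha(p)$.

Now let $0\le a<\alpha(p)$ and $\kappa=\log X$. At points of $\D$ with $\kappa^{-3}\le X(1-|\xi|^2)\le\kappa^3$ we have
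\[
\log\frac e{1-|\xi|^2}=\kappa+O(\log\kappa).
\]
So $\kappa^am_a$ satisfies the hypotheses of Proposition \ref{Lower} i) for large $X$. Hence $\|m_a(D)\|_{\B(L_p)}\gtrsim\kappa^{\alpha(p)-a}$, and letting $X\to\infty$ shows that $m_a(D)$ is unbounded.
\end{proof}

\end{document}
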